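\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Rank}{Rank}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{The distribution of the torsion burst in random simplicial complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study torsion in the homology of the Linial--Meshulam process. In dimension $2$, we prove that the Sylow subgroups of the largest torsion group at finitely many odd primes are asymptotically independent and follow the Cohen--Lenstra distribution. This was conjectured by Kahle, Lutz, Newman and Parsons. We show that their conjecture fails at the prime $2$.

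In every dimension, we prove that there is no torsion before the Linial--Peled threshold, and that this is the threshold for top homology over every field. After the threshold, in dimension $2$, odd torsion never appears, but $2$-torsion is present with probability bounded away from zero. Thus a conjecture of \L uczak and Peled is true below the threshold and false above it.
\end{abstract}

\maketitle

\section{Introduction}

We first describe the model. Fix $d\ge2$, and give the $(d+1)$-element subsets of $\{1,\dots,n\}$ independent uniform arrival times in $[0,n]$. The complex $Y(t)$ has complete $(d-1)$-skeleton, and its $d$-faces are the sets that have arrived by time $t$. This is the Linial--Meshulam complex \cite{LM,MW} with face probability $t/n$. We write $Y_m$ for the complex formed by the first $m$ faces, $\Gamma_m$ for the torsion subgroup of $H_{d-1}(Y_m;\Z)$, and $N=\binom nd$. A \emph{hollow simplex} is a subcomplex that is the boundary of a $(d+1)$-simplex.

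Let $\lambda_d>0$ solve $\lambda(e^\lambda-1)=(d+1)(e^\lambda-1-\lambda)$, and put
\[c_d=\lambda_d(1-e^{-\lambda_d})^{-d}.\]
For example, $\lambda_2=2.149\ldots$ and $c_2=2.753\ldots$. For $d=2$, let $LT_n$ be the first group of largest order among the $\Gamma_m$. Let $T+1$ be the first $m$ for which $H_2(Y_m;\Q)$ is not spanned by hollow simplices. We write \emph{whp} for ``with probability tending to $1$''.

\begin{theorem}\label{CL}
Let $d=2$, and let $p_1,\dots,p_s$ be distinct odd primes. Let $P_i$ be a finite abelian $p_i$-group, and let $LT_{n,i}$ be the $p_i$-Sylow subgroup of $LT_n$. Then
\[\lim_{n\to\infty}\P(LT_{n,i}\simeq P_i\text{ for all }i)=\prod_{i=1}^s\Big(|\Aut(P_i)|^{-1}\prod_{j=1}^\infty(1-p_i^{-j})\Big).\]
Moreover, whp $LT_n\simeq\Gamma_T$ and $T=(c_2/3+o(1))N$.
\end{theorem}

\begin{theorem}\label{away}\hfill
\begin{enumerate}
\item Let $d\ge2$ and $c<c_d$. Whp, for all $t\le c$, the group $H_{d-1}(Y(t);\Z)$ is torsion-free, and $H_d(Y(t);\Bbbk)$ is spanned by hollow simplices for every field $\Bbbk$.
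\item Let $d=2$ and $c>c_2$. Whp, for all $t\ge c$, the torsion subgroup of $H_1(Y(t);\Z)$ is a $2$-group.
\end{enumerate}
\end{theorem}

The prime $2$ is a real exception. Let $\Rank_2$ denote the rank of the $2$-Sylow subgroup.

\begin{theorem}\label{two}
Let $d=2$. Let $\Gamma$ be either $LT_n$ or the torsion subgroup of $H_1(Y(c);\Z)$ for a fixed $c>c_2$. There is a constant $M$ such that, for all $h\ge1$,
\[\liminf_{n\to\infty}\P(\Rank_2(\Gamma)\ge h)\ge(Mh)^{-2h}.\]
\end{theorem}

Under the Cohen--Lenstra distribution this probability would be $O(2^{-h^2})$.

The distribution in Theorem \ref{CL} comes from the heuristics for class groups \cite{CL}. It is the limit law of cokernels of Haar random $p$-adic matrices \cite{FW} and of matrices with independent entries \cite{Wood}. M\'esz\'aros \cite{Mreg} showed that it also governs sandpile groups of random regular digraphs, whose matrices have boundedly many nonzero entries in each row. Boundary matrices of random complexes are just as sparse, but the positions of their entries are also constrained by the geometry of the simplex.

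Experiments show that $\Gamma_m$ is usually trivial except during a short \emph{torsion burst}. Kahle, Lutz, Newman and Parsons \cite{KLNP} conjectured that every Sylow subgroup of $LT_n$ is asymptotically Cohen--Lenstra distributed. Theorems \ref{CL} and \ref{two} decide this for every prime. \L uczak and Peled \cite{LuP} conjectured that $H_{d-1}(Y(t);\Z)$ is whp torsion-free whenever $t$ stays away from $c_d$. Theorem \ref{away} proves this below $c_d$. For $d=2$, Theorems \ref{away} and \ref{two} show that above $c_2$ it fails exactly at the prime $2$.

Aronshtam and Linial \cite{AL} proved that $H_d(Y(c);\Bbbk)\ne0$ whp for $c>c_d$. Linial and Peled \cite{LP} proved the matching result below $c_d$ for $\Bbbk=\mathbb R$, by a spectral method. Theorem \ref{away}(1) extends it to all fields simultaneously. The results on integral homology in \cite{HKP,LuP,NP} concern times of order $\log n$.

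We do not compute surjective moments as in \cite{Mreg,Wood}, because the homology has a free part of rank $\Theta(N)$. We prove a mixing property for a typical complex instead. Near time $c_2$, every cocycle with values in a fixed cyclic group either almost vanishes or has almost no bias on a certain dense set of triangles (Theorem \ref{dich}). This rests on the following entropy inequality.

Let $V$ be a finite abelian group, and let $X=(X_e)$ be a random $V$-valued $(d-1)$-cochain. Write $\Ent$ for Shannon entropy, and for a $d$-face $\tau$ put
\[I_\tau(X)=\sum_{e\subset\tau}\Ent(X_e)-\Ent((X_e)_{e\subset\tau}).\]
We call $X$ \emph{$\zeta$-regular} if the average of $I_\tau(X)$ over all $\binom n{d+1}$ faces is at most $\zeta$.

\begin{theorem}\label{entropy}
For all $d,c,V$ and $\eps>0$ there is $\zeta>0$ such that whp every $\zeta$-regular $X$ satisfies
\[\Ent(X)+\sum_{\tau\in Y(c)}I_\tau(X)\le\sum_e\Ent(X_e)+\eps N.\]
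\end{theorem}

Here the law of $X$ may depend on $Y(c)$ in any way. A first consequence is that Betti numbers hardly depend on the field.

\begin{theorem}\label{betti}
For fixed $d$ and $c$, whp
\[\max_{p\text{ prime}}\dim H_d(Y(c);\F_p)-\dim H_d(Y(c);\Q)=o(N).\]
\end{theorem}

Several ideas are taken from earlier work. Entropy inequalities obtained by counting are used for random regular graphs by Backhausz and Szegedy \cite{BS}. Lemma \ref{pin} is a version of the pinning lemma, which was applied to ranks of sparse matrices in \cite{ACGM,CEGHR}. M\'esz\'aros \cite{Mgraphon} obtained $o(n^2)$ bounds on mod $p$ homology for determinantal hypertrees and $1$-out complexes, using graph limits. The five-vertex obstruction behind Theorem \ref{two} is the one he found for hypertrees \cite{Mtwo}. Counting cocycles of minimal support goes back to \cite{LM,MW,NP}, and limiting the number of relevant primes by a determinant bound appears in \cite{HKP}.

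We do not determine the order of $LT_n$, which is expected to be $e^{\Theta(n^2)}$.

\medskip
\noindent\textbf{The structure of the paper.}
Section \ref{prel} lists the results we quote. Section \ref{secent} proves the statements that hold in all dimensions. From Section \ref{secsmall} on, $d=2$. That section describes the small cocycles and the core. Section \ref{seclarge} proves the mixing property, and Section \ref{seconly} shows that only small cocycles escape it. Theorems \ref{CL} and \ref{two} are proved in Sections \ref{secCL} and \ref{sectwo}. Two probability estimates are deferred to Section \ref{secbounds}.

\section{Preliminaries}\label{prel}

A \emph{face} is a $d$-face, and a \emph{ridge} is a $(d-1)$-face. A \emph{cochain} is a function on oriented ridges, and a \emph{cycle} is a $d$-cycle. A cochain $f$ \emph{violates} $\tau$ if $f(\partial\tau)\ne0$. Cocycles of $Y$ modulo coboundaries form $\Hom(H_{d-1}(Y;\Z),V)$. The \emph{$\Bbbk$-shadow} of $Y$ consists of the faces violated by no $\Bbbk$-valued cocycle. A new face creates a cycle exactly when it lies in the shadow.

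There is no $p$-torsion in $H_{d-1}(Y;\Z)$ if and only if all $\F_p$-cycles lift to integral ones, and the same holds for cocycles. By Hadamard's inequality,
\begin{equation}\label{had}
|\Gamma_m|\le(d+1)^{m/2}.
\end{equation}

When we say that whp all quantities in a family are $o(N)$, the bound is uniform over the family. For $d=2$ and bounded $t$, the following standard facts hold whp. Every edge lies in at most $\log n$ faces, and every vertex in $O(n)$ faces. Only $o(n^3)$ faces would complete a hollow simplex. The squares of the edge degrees sum to $O(N)$, so any $o(N)$ edges meet only $o(N)$ faces. We use the last fact without comment.

\begin{theorem}[Linial, Peled \cite{LP}]\label{thLP}
If $c<c_d$, then whp $H_d(Y(c);\Q)$ is spanned by hollow simplices.
\end{theorem}

The expected number of hollow simplices is bounded. A nonempty family of faces is a \emph{core} if no ridge lies in exactly one of them.

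\begin{theorem}[Aronshtam, Linial, \L uczak, Meshulam {\cite[Theorem 4.1]{ALLM}}]\label{thALLM}
For all $d,c$ there is $\delta>0$ such that whp every core in $Y(c)$ with at most $\delta N$ faces contains a hollow simplex.
\end{theorem}

The support of a cycle is a core. By induction on the support, every cycle with at most $\delta N$ faces is then a combination of hollow simplices, over any field.

\begin{theorem}[Bordenave, Lelarge, Salez \cite{BLS}]\label{thBLS}
Suppose that finite bipartite graphs converge locally to the unimodular two-type Galton--Watson tree whose left and right degrees have generating functions $\varphi,\psi$ and finite means. Then the proportion of left vertices missed by a maximum matching tends to
\[\max_{0\le x\le1}\ \varphi\Big(1-\frac{\psi'(x)}{\psi'(1)}\Big)-\frac{\varphi'(1)}{\psi'(1)}\big(1-\psi(x)-(1-x)\psi'(x)\big).\]
\end{theorem}

\section{The entropy inequality and the subcritical phase}\label{secent}

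\subsection{The proof of Theorem \ref{entropy}}
Let $L$ be a large integer. For an $L$-tuple $x$ of cochains, let $\hat x$ be a uniformly chosen member of the tuple. Put
\[\Psi(X)=\sum_{\tau\in Y(c)}I_\tau(X)-\sum_e\Ent(X_e),\qquad B=(L+1)^{|V|^{d+1}}.\]
Call $x$ \emph{tame} if the average of $e^{LI_\tau(\hat x)}$ over all faces is at most $2LB$. For a fixed tame $x$, independence of the faces gives
\[\E\prod_{\tau\in Y(c)}\frac{e^{LI_\tau(\hat x)}}{2LB}\le\exp\Big(\frac cn\binom n{d+1}\Big)\le e^{cN}.\]
At most $e^{L\Ent(\nu)}$ sequences in $V^L$ have empirical distribution $\nu$, and there are at most $B$ such distributions. Hence $\sum_x\prod_ee^{-L\Ent(\hat x_e)}\le B^N$. Whp $Y(c)$ has at most $cN$ faces, so Markov's inequality gives, whp,
\begin{equation}\label{tame}
\sum_{x\text{ tame}}e^{L\Psi(\hat x)}\le e^{O(N\log L)}.
\end{equation}

Fix such a complex, and let $x$ consist of $L$ independent copies of $X$. Suppose for a moment that the variables $(X_e)_{e\subset\tau}$ are independent. Their empirical distribution equals $\nu$ with probability at most $e^{-LD}$, where $D$ is the relative entropy of $\nu$ from their law. On this event $D\ge I_\tau(\hat x)$, so $\E e^{LI_\tau(\hat x)}\le B$. In general, Pinsker's inequality gives
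\[\E e^{LI_\tau(\hat x)}\le B+L|V|^{L(d+1)}\sqrt{I_\tau(X)}.\]
If $\zeta$ is small in terms of $L$, then $x$ is therefore tame with probability at least $1-1/L$.

Conditionally on being tame, $\Ent(x)+L\,\E\Psi(\hat x)$ is at most the logarithm of the sum in \eqref{tame}, by Jensen's inequality. Conditionally on not being tame, it is $O(LN)$. Thus
\[L\Ent(X)+L\,\E\Psi(\hat x)\le O(N\log L).\]
By the law of large numbers, $|\E\Psi(\hat x)-\Psi(X)|/N\to0$ as $L\to\infty$, uniformly in $X$ and $n$. Dividing by $L$ finishes the proof.\qed

\medskip
Every random cochain can be made regular at little cost.

\begin{lemma}\label{pin}
Fix $d,V$ and $\zeta>0$, and let $n$ be large. Any random cochain $X$ can be conditioned on its values on some set of ridges so that the resulting $X'$ is $\zeta$-regular and $\Ent(X')\ge\Ent(X)-\zeta N$.
\end{lemma}
\begin{proof}
For a vertex set $W$, let $X^W$ be the restriction of $X$ to the ridges meeting $W$. The quantity $I_\tau$ is at most the sum, over $e\subset\tau$, of the mutual information between $X_e$ and the values on the other ridges of $\tau$. If $\tau=e\cup\{v\}$, all these other ridges contain $v$. Therefore
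\[\sum_\tau I_\tau(X\mid X^W)\le\sum_v\sum_e\big(\Ent(X_e\mid X^W)-\Ent(X_e\mid X^{W\cup\{v\}})\big).\]
Fix $\xi>0$. If the terms on the left have average greater than $\xi^2$, adding a suitable vertex to $W$ lowers $\sum_e\Ent(X_e\mid X^W)$ by $\Omega(\xi^2N)$. So some $W$ of bounded size makes the average at most $\xi^2$. We have $\Ent(X^W)=o(N)$, and the conditional law is $\xi$-regular with probability at least $1-\xi$. One of the $\xi$-regular conditional laws has entropy at least $\Ent(X)-\xi N\log|V|-o(N)$. Take $\xi$ small.
\end{proof}

\subsection{The proof of Theorem \ref{betti}}
By \eqref{had}, the difference of the dimensions is $O(N/\log p)$, so it suffices to treat a fixed $p$. Apply Lemma \ref{pin} to a uniform $\F_p$-cocycle $X$. Then $X'$ is uniform on an affine space. Let $U$ be the set of ridges on which $X'$ is not constant, and let $u$ be the number of faces of $Y(c)$ containing a ridge of $U$. Each of these faces has $I_\tau(X')\ge\log p$. By Theorem \ref{entropy}, the space of $\F_p$-cocycles has dimension at most $|U|-u+o(N)$. The rational cocycles supported on $U$ have dimension at least $|U|-u$. Hence the ranks of the boundary matrix over $\F_p$ and $\Q$ differ by $o(N)$.\qed

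\subsection{The proof of Theorem \ref{away}(1)}
Take $c<c'<c_d$, take $\delta$ from Theorem \ref{thALLM}, and condition on a typical $Y(c')$. It is enough to show that, for every $p$, fewer than $\delta N$ faces of $Y(c)$ lie in $\F_p$-cycles. Indeed, this property passes to subcomplexes and forces all cycles to be combinations of hollow simplices.

If $H_{d-1}(Y(c');\Z)$ has no $p$-torsion, the property follows from Theorem \ref{thLP}. By \eqref{had}, only $O(N)$ primes remain. For each of them the cycle space has dimension $o(N)$, by Theorem \ref{betti}. We reach $Y(c)$ by deleting $\Omega(N)$ uniformly random faces. As long as $\delta N$ faces lie in cycles, each deletion lowers the dimension with probability $\Omega(1)$. So each prime fails with probability $e^{-\Omega(N)}$, and a union bound applies.\qed

\section{Small cocycles and the core}\label{secsmall}

From now on $d=2$, $t_0=2.75<c_2$ and $\ell=\log^2n$. A set of edges is \emph{small} if it has at most $\ell$ elements. A cochain is small if its support is.

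\subsection{Clusters and circuits}
A \emph{tree} on an edge set $S$ consists of a root edge and, for each other edge of $S$, a parent edge and a face containing both. The faces must be distinct, and following parents must lead to the root. We call $S$ a \emph{cluster} of $Y$ if it has a tree made of faces of $Y$, and at most one face of $Y$ has exactly one edge in $S$.

A cluster is a connected graph, so it has vertex degrees and a cycle rank. Let $\mathcal S_j$ be the family of small sets of cycle rank at least $j$ that are clusters at some time $t\ge t_0$. Let $\mathcal S_j^+$ be the subfamily for which, at such a time or after the next arrival, at least $|S|$ faces of the complex have two or more edges in $S$. The next lemma is proved in Section \ref{secbounds}.

\begin{lemma}\label{cluster}\hfill
\begin{enumerate}[(i)]
\item There is $\delta_0>0$ such that whp, at all times $t\ge t_0$, every cluster with at most $\delta_0N$ edges and maximum degree at most $n/8$ is small.
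\item For fixed $j$, we have $\E\sum_{S\in\mathcal S_j}|S|^2=O(n^{2-j})$ and $\E\sum_{S\in\mathcal S_j^+}|S|^2=O(n^{1-j})$.
\end{enumerate}
\end{lemma}

A \emph{circuit} is a nonzero cocycle over a field whose support is minimal under inclusion. Every cocycle is a sum of circuits supported within its support.

\begin{lemma}\label{circuit}
Let $f$ be a circuit with support $S$.
\begin{enumerate}[(i)]
\item The set $S$ is a cluster.
\item Suppose that the characteristic is not $2$ and $S$ has cycle rank at most $1$. Then $f$ is a multiple of an integral cocycle with values $\pm1$ on $S$ and $0$ elsewhere. If the cycle rank is $0$, then $f$ violates no face with two edges in $S$.
\end{enumerate}
Whp the following hold at all times $t\ge t_0$.
\begin{enumerate}[(i)]\setcounter{enumi}{2}
\item For every odd $p$, each small $\F_p$-circuit is the reduction of a small integral cocycle.
\item Over any field, when a face $\tau$ arrives, the new span of the small cocycles consists of all members of the old span that do not violate $\tau$.
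\end{enumerate}
\end{lemma}
\begin{proof}
(i) No face of the complex has exactly one edge in $S$. Choose a root $e_0\in S$. The columns of the coboundary matrix indexed by $S\setminus\{e_0\}$ are independent. Take a nonzero maximal minor and a nonzero term in its expansion. This assigns distinct faces $\tau_e\supset e$ to these edges. Draw arrows to $e$ from the other edges of $\tau_e$ in $S$. The edges not reachable from $e_0$ index a diagonal block of a block triangular form of the minor. This block is invertible and annihilates the restriction of $f$, so it is empty. The arrows therefore contain a tree.

(ii) Link two edges of $S$ if they are the only edges of $S$ in some face of the complex. Linked edges $vx,vy$ satisfy $f(vx)=f(vy)$. If no face of the complex has three edges in $S$, then $f$ has values $\pm1$ after scaling. As $1\ne-1$, these signs form an integral cocycle. If $S$ has cycle rank $0$, then $f$ is constant on the edges oriented from one side of its bipartition to the other, which gives the last assertion.

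Suppose now that a face $xyz$ has three edges in $S$. Then $S$ is this triangle with trees attached. The links have at most two connected classes, as otherwise the cocycles supported on $S$ would have dimension at least $2$. So a chain of links joins two sides of the triangle. A shortest such chain runs through the tree attached at one vertex, say from $xy$ to $xz$. The bipartition argument gives $f(xy)=f(xz)$. Hence $f(yz)=0$, a contradiction.

(iii) If fewer than $|S|$ faces meet $S$, there is a primitive integral cocycle supported in $S$, and its reduction is proportional to $f$. Otherwise (ii) applies, since whp $\mathcal S_2^+$ is empty.

(iv) The members of the old span that do not violate $\tau$ are spanned by combinations of two small cocycles. These are sums of circuits with at most $2\ell$ edges, which are small by Lemma \ref{cluster}(i).
\end{proof}

\subsection{The core and the frozen edges}
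Let $K(t)$ be the largest core in $Y(t)$, and let $C(t)$ be its set of edges. An edge is \emph{frozen} if all small rational cocycles vanish on it. Let $F(t)$ be the graph of frozen edges. All three sets increase with $t$.

\begin{lemma}\label{collapse}
Whp, for all $t\in[t_0,3]$, there is a set $J$ of edges outside $C(t)$ with the following properties. For any coefficient group, a cocycle of $K(t)$ together with arbitrary values on $J$ extends uniquely to a cocycle of $Y(t)$. The integral extension $g_j$ of the indicator of $j\in J$ is small. Data that vanish on $J$ and on all but $o(N)$ edges of $C(t)$ have an extension with support of size $o(N)$.
\end{lemma}
\begin{proof}
In successive rounds, remove all faces that have a free edge, that is, an edge lying in no other remaining face. What remains is $K(t)$. List the removed faces as $\tau_1,\tau_2,\dots$, with chosen free edges $e_1,e_2,\dots$. Let $J$ consist of the edges that are neither in $C(t)$ nor chosen. The unique extension is found by solving for the values on the $e_i$ in reverse order.

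Draw arrows to $e_i$ from the other edges of $\tau_i$. For $e\notin C(t)$, let $D_e$ be the set of edges reachable from $e$. A face meeting $D_e$ has two edges in it, unless it is the face removed with $e$. So $D_e$ is a cluster. The arrows form no directed cycle, so these clusters are distinct. If the clusters of all out-neighbours of $e$ are small, then $|D_e|\le1+\ell\log n$. By induction and Lemma \ref{cluster}(i), every $D_e$ is small. The support of $g_j$ lies in $D_j$.

Outside $C(t)$, the last extension in the statement is supported on $o(N)$ of the sets $D_{e_i}$. Their total size is $o(N)$, by Lemma \ref{cluster}(ii) and the Cauchy--Schwarz inequality.
\end{proof}

Let $\alpha=\alpha(t)$ be the largest root of $\alpha=1-e^{-t\alpha^2}$, and put $\lambda=t\alpha^2$. These functions are smooth and increasing on $[t_0,3]$, with $\lambda(c_2)=\lambda_2$ and $\alpha(c_2)=0.8834\ldots$. We write $o_k(1)$ for a quantity that tends to $0$ when $n\to\infty$ and then $k\to\infty$.

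\begin{lemma}\label{local}
Fix $t\in[t_0,3]$.
\begin{enumerate}[(i)]
\item For any fixed set of edges, the events $e\in F(t)$ are asymptotically independent, with probability $\alpha$. The same holds for $C(t)$, with probability $1-(1+\lambda)e^{-\lambda}$.
\item The edge--face incidence graph of $K(t)$ converges locally in probability to the unimodular Galton--Watson tree with face degree $3$ and edge degree $\mathrm{Poisson}(\lambda)$ conditioned to be at least $2$.
\item Whp $|C(t)\setminus F(t)|=o(N)$. All but $o_k(1)N$ frozen edges are obtained from $C(t)$ in $k$ rounds of adding the third edge of each face of $Y(t)$ that already has two edges in the set.
\end{enumerate}
\end{lemma}
\begin{proof}
The neighbourhoods of finitely many edges in the incidence graph of $Y(t)$ converge to independent trees. In these trees each edge has $\mathrm{Poisson}(t)$ child faces, and each face has two child edges.

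Surviving $k$ rounds of removal is a local property. If $\tau_i$ is removed after round $k$, then $|D_{e_i}|\ge k$. Lying in the support of a circuit with at most $k$ edges is also a local property. By Lemma \ref{cluster}(ii), these two properties describe $K(t)$ and the complement of $F(t)$ up to $o_k(1)N$ errors. So we may compute in the tree.

Call an edge \emph{anchored} if it is the root of an infinite subtree in which each edge has one child face together with both children of that face. This has probability $\alpha$. The number of child faces with two anchored children is $\mathrm{Poisson}(\lambda)$. The root is in the core exactly when this number is at least $2$, and then these faces are its core faces.

A cocycle that is nonzero at an anchored root is nonzero along an infinite path. If the root is not anchored, then anchoring already fails at some finite depth. Choosing recursively, in each child face, a child where it fails at a smaller depth gives a finite cocycle that is nonzero at the root. This proves (i), (ii) and the first part of (iii).

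An anchored edge has exactly one child face with two anchored children with probability $\lambda/(e^\lambda-1)<1/2$. Following such faces until core edges are reached gives a subcritical branching process, which proves the rest.
\end{proof}

It follows that whp $|C(t)|-|K(t)|=(\Delta(t)+o(1))N$, where
\[\Delta(t)=1-(1+\lambda)e^{-\lambda}-\lambda(1-e^{-\lambda})/3.\]
We have $\Delta(c_2)=0$, and $0<\Delta(t)=O(c_2-t)$ for $t_0\le t<c_2$. By monotonicity, $C(t)$ and $F(t)$ change by $o(N)$ edges during a time interval of length $o(1)$.

\begin{corr}\label{dim}
Fix $t\in[t_0,c_2]$. Whp, over every field, the restrictions to $F(t)$ of the cocycles of $Y(t)$ have dimension at most $(\Delta(t)+o(1))N$. Over $\Z/a\Z$ they form a group of order at most $a^{(\Delta(t)+o(1))N}$.
\end{corr}
\begin{proof}
The $g_j$ vanish on $F(t)$, so the restriction to $C(t)$ determines the restriction to $F(t)$. The cocycles of the core have dimension $|C(t)|-|K(t)|+\dim H_2(Y(t);\Bbbk)$. The last term is $o(N)$ for $t<c_2$ by Theorem \ref{away}(1), and hence also for $t=c_2$. For $\Z/a\Z$, use a composition series.
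\end{proof}

\section{Behavior of large cocycles}\label{seclarge}

Write $K,C,F$ for $K(c_2),C(c_2),F(c_2)$. Fix $V=\Z/a\Z$ and $\chi(x)=e^{2\pi ix/a}$. For a cochain $f$, put
\[b(f)=n^{-3}\sum_\tau\chi(f(\partial\tau)),\qquad w(f)=n^{-3}|\{\tau:f(\partial\tau)\ne0\}|,\]
where $\tau$ runs over the ordered triples that span a triangle of $F$. Whp there are $(\alpha(c_2)^3+o(1))n^3>0.68n^3$ such triples. Note that $b(f)$ is real, and that $w$ makes sense for any coefficient group.

\begin{theorem}\label{dich}
For all $a$ and $\eta>0$ there is $\eps>0$ such that whp every $V$-valued cochain $f$ violating at most $n^{3/2}$ faces of $Y(c_2-\eps)$ satisfies $|b(f)|\le\eta$ or $w(f)\le\eta$.
\end{theorem}

\subsection{Two properties of the critical core}

\begin{lemma}\label{hall}
There is a function $\beta$ with $\beta(\sigma)/\sigma\to0$ as $\sigma\to0$ such that, for each $\sigma\in(0,1)$, whp every $h:C\to[0,1]$ satisfies
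\[\sum_{e\in C}h_e\le\sum_{\tau\in K}\Big((1-\sigma)\max_{e\subset\tau}h_e+\sigma\avg_{e\subset\tau}h_e\Big)+(\beta(\sigma)+o(1))N.\]
\end{lemma}
\begin{proof}
In the incidence graph of $K$, let each face independently, with probability $\sigma$, keep only one uniformly chosen incidence. Put $\lambda=\lambda_2$ and $\varphi(y)=(e^{\lambda y}-1-\lambda y)/(e^\lambda-1-\lambda)$. The new degrees have generating functions $\varphi(2\sigma/3+(1-2\sigma/3)y)$ and $(1-\sigma)x^3+\sigma x$. By Theorem \ref{thBLS}, a maximum matching misses a proportion $\beta(\sigma)+o(1)$ of $C$, where $\beta(\sigma)=\max_{[0,1]}\Phi_\sigma$ and
\[\Phi_\sigma(x)=\varphi\big(1-(1-\sigma)x^2-\sigma/3\big)-(1-\sigma)(1-3x^2+2x^3).\]
Bound $h$ at each matched edge by the maximum over the remaining incidences of its face. Averaging over the truncation gives the inequality.

Since $\varphi'(y)=3(e^{\lambda y}-1)/(e^\lambda-1)$, on $(0,1)$ the derivative $\Phi_0'$ has the sign of
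\[g(x)=\log\big(1+(1-x)(e^\lambda-1)\big)-\lambda(1-x^2).\]
We have $g(0)=g(1)=0$, $g'(0)<0$ and $g'''<0$. So $\Phi_0$ initially decreases and has at most one critical point in $(0,1)$. As $\Phi_0(0)=\Phi_0(1)=0$, it is negative on $(0,1)$. Thus the maximizers of $\Phi_\sigma$ approach $\{0,1\}$ as $\sigma\to0$. At both points $\partial_\sigma\Phi_\sigma$ vanishes when $\sigma=0$. Hence $\beta(\sigma)=o(\sigma)$.
\end{proof}

\begin{lemma}\label{expand}
For each $\eta>0$ there is $\kappa>0$ such that whp every $2$-colouring of $C$ with both classes of size at least $\eta N$ has at least $\kappa N$ bichromatic faces in $K$.
\end{lemma}
\begin{proof}
Choose $t<c_2$ so that whp $|C\setminus C(t)|\le\eta N/4$. By Lemma \ref{local}(i) and a second moment computation, almost all pairs $e,e'\in C(t)$ have $\Omega(n^2)$ edges that span a $4$-clique of $C(t)$ with each of $e$ and $e'$. If $e,e'$ have different colours, one of these two cliques contains a bichromatic triangle. So a colouring of $C(t)$ with both classes of size at least $\eta N/2$ has $\Omega(n^3)$ bichromatic triangles. For some $\kappa_1>0$, given $Y(t)$ and such a colouring, at least $\kappa_1N$ of these triangles arrive by time $c_2$, except with probability $e^{-\kappa_1N}$. They all belong to $K$.

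Choose $\lfloor\kappa_1N\rfloor$ random seeds in $C(t)$, and assign to each edge of $C(t)$ a nearest seed in $K(t)$, or any seed if none can be reached. The limit tree is infinite, so all but $o_k(1)N$ edges are within distance $k$ of their seed. Whp the conclusion above holds for all the at most $2^{\kappa_1N}$ colourings induced from the seeds.

Suppose that a colouring as in the statement has fewer than $\kappa N$ bichromatic faces. If $k$ is large and then $\kappa$ is small, it differs on an arbitrarily small proportion of $C(t)$ from the colouring induced by its values on the seeds. The induced colouring then has both classes of size at least $\eta N/2$ and fewer than $\kappa_1N$ bichromatic faces, a contradiction.
\end{proof}

\subsection{The case of equality in the entropy inequality}

\begin{prop}\label{rigid}
For each $\theta>0$ there is $\zeta>0$ such that whp the following holds. Let $X$ be $\zeta$-regular, and let $X(\partial\tau)$ be deterministic for all but $\zeta N$ faces of $Y(c_2)$. Then
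\[\sum_{e\in F}\Ent(X_e)\le\theta N\qquad\text{or}\qquad\sum_{e\in F}|\E\chi(X_e)|\le\theta N.\]
\end{prop}
\begin{proof}
It suffices to let $\zeta\to0$ with $n$ and prove that one of the sums is $o(N)$. Put $h_e=\Ent(X_e)$. Fix $k$, and enlarge $C$ by $k$ rounds as in Lemma \ref{local}(iii). Choose one face responsible for each added edge $e$. Let $i_e$ be the mutual information between the values of $X$ on its other two edges.

If $X(\partial\tau)$ is deterministic, then for each edge $e$ of $\tau$, the quantity $I_\tau(X)-h_e$ is the mutual information between the values on the other two edges. Replace $X$ by $0$ outside the enlarged set. This preserves regularity, so Theorem \ref{entropy} gives
\[\sum_{\tau\in K}I_\tau(X)+\sum_{e\text{ added}}i_e\le\sum_{e\in C}h_e+o(N).\]
Combining this with Lemma \ref{hall}, we obtain
\[\sum_{\tau\in K}\big(I_\tau(X)-\max_\tau h\big)+\sigma\sum_{\tau\in K}\big(\max_\tau h-\avg_\tau h\big)+\sum_{e\text{ added}}i_e\le(\beta(\sigma)\log a+o(1))N.\]
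Apart from $o(N)$ bounded terms, all summands are nonnegative. Letting $\sigma\to0$ shows that each of the three sums is $o(N)$. So on all but $o(N)$ faces of $K$, the three values have deterministic signed sum and pairwise mutual information $o(1)$.

Three pairwise independent variables with constant sum are uniform on cosets of a common subgroup. Indeed, conditioning on one of them shows that differences of elements of its support stabilize the laws of the other two. By compactness, on almost all faces of $K$ the three laws are within $o(1)$ of this form. By Lemma \ref{expand}, the same subgroup $V_0$ occurs at all but $o(N)$ edges of $C$.

If $V_0=0$, then $h_e=o(1)$ at almost all edges of $C$. This passes to almost all added edges by subadditivity. If $V_0\ne0$, then $\chi$ is nontrivial on $V_0$, so $\E\chi(X_e)=o(1)$ at almost all edges of $C$. This passes to almost all added edges because $\sum i_e=o(N)$. Finally let $k\to\infty$ and use Lemma \ref{local}(iii).
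\end{proof}

\subsection{The proof of Theorem \ref{dich}}
Choose $\theta$ small in terms of $a$ and $\eta$. Take $\zeta\le\theta^2$ as in Proposition \ref{rigid}, and let $\eps$ be much smaller than $\zeta$. Put $t=c_2-2\eps$. Define $b'$ like $b$, but with $F(t)$ in place of $F$, so that $|b-b'|=O(\eps)$. Let $\mathcal B$ be the set of cochains that violate at most $n^{3/2}$ faces of $Y(t)$ and have $|b'|\ge\eta/2$.

By Corollary \ref{dim}, the cocycles of $Y(t)$ have at most $2^{M\eps N}$ restrictions to $F(t)$, where $M$ depends only on $a$. Put $r=\lfloor\eta/(10M\eps)\rfloor$. Greedily choose disjoint sets $E_1,\dots,E_r\subset F(t)$ so that the values of a cocycle on $E_j$ determine its values on $F(t)\setminus(E_1\cup\dots\cup E_{j-1})$. Each chosen edge at least halves the group of restrictions that vanish so far, so $|E_j|\le M\eps N$. Put $F'=F(t)\setminus\bigcup_jE_j$. This set depends only on $Y(t)$, and whp $|F\setminus F'|\le\eta N/8$.

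We claim that whp $\mathcal B$ has at most $e^{\eta\eps N/10}$ restrictions to $F'$. Choose one member of $\mathcal B$ for each restriction. Sort these by the sign of $b'$ and by their values on the boundaries of the faces of $Y(t)$. There are $e^{o(N)}$ classes. Let $X$ be uniform on the largest class, and let $X'$ be given by Lemma \ref{pin} with parameter $\theta\eps$.

Proposition \ref{rigid} applies to $X'$. In its second alternative, regularity and Pinsker's inequality would give $|\E b'(X')|=O(\theta)$, which is impossible. So the first alternative holds. Since $X'$ is determined by its values on any one $E_j$,
\[\Ent(X')\le\frac1r\sum_{e\in F}\Ent(X'_e)\le\frac{\theta N}r=O(M\theta\eps N/\eta).\]
This proves the claim.

If $w(f)>\eta$, then $f$ violates at least $\eta n^3/12$ unordered triangles of $F'$. Given $Y(t)$ and a restriction with this property, the probability that at most $n^{3/2}$ of them arrive by time $c_2-\eps$ is at most $e^{-\eta\eps N/7}$. A union bound over the restrictions of $\mathcal B$ finishes the proof.\qed

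\section{Only the small cocycles fail to mix}\label{seconly}

Let $\eps_n\to0$ sufficiently slowly, and put $t_\pm=c_2\pm\eps_n$. At time $t_-$, Theorem \ref{dich} holds with $\eta=o(1)$. We now identify the cocycles in its second alternative.

\begin{prop}\label{onlysmall}\hfill
\begin{enumerate}[(i)]
\item Fix a prime $p$ and a sequence $\eta_n\to0$. Whp, for all $t\in[t_-,t_+]$, every $\F_p$-cocycle $f$ of $Y(t)$ with $w(f)\le\eta_n$ is a sum of a coboundary and small circuits.
\item Whp, for every prime $p$, every $\F_p$-cocycle of $Y(t_+)$ is such a sum.
\end{enumerate}
\end{prop}

This implies Theorem \ref{away}(2). By Lemma \ref{circuit}(iv), the conclusion of (ii) persists at all later times. By Lemma \ref{circuit}(iii), all $\F_p$-cocycles then lift to integral ones for every odd $p$.

We need three lemmas. The first is the usual cone argument.

\begin{lemma}\label{cone}
Whp every cochain $f$, with values in any abelian group, agrees with a coboundary on all but $(O(w(f))+o(1))N$ edges of $F$.
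\end{lemma}
\begin{proof}
By Lemma \ref{local}(i), after discarding $o(n)$ vertices $F$ has minimum degree at least $0.88n$. Any five vertices then have at least $0.4n$ common neighbours. Choose a random vertex $x$ and, for each $y$, a random common neighbour $y'$ of $x$ and $y$. Put $g(y)=f(xy')+f(y'y)$. Take a random edge $yz$ and a random common neighbour $u$ of $x,y',y,z,z'$. If $f(yz)\ne g(z)-g(y)$, then $f$ violates one of the five triangles joining $u$ to the closed walk $xy'yzz'x$. Each of these triangles takes any given value with probability $O(n^{-3})$.
\end{proof}

The next lemma is proved in Section \ref{secbounds}.

\begin{lemma}\label{giant}
Let $B$ be a graph with between $0.9999n$ and $n$ vertices and minimum degree at least $0.882n$. Keep each edge independently with probability $t_0/n$. With probability $1-e^{-\Omega(n)}$, some component has at least $0.878n$ vertices.
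\end{lemma}

\begin{lemma}\label{hub}
The following holds for a sufficiently small $\delta_1\in(0,\delta_0]$. Suppose that for each vertex $v$ we are given at most $n^3$ sets $\Sigma$ of faces, determined by the arrival times of the faces avoiding $v$. Suppose that whp each of them contains all but $o(n^3)$ triangles of $F$.

Then whp, for every $v$ and every cocycle $f$ of $Y(t_0)$ that has support of size at most $\delta_1N$ and violates no face of one of the sets given for $v$, the function $u\mapsto f(vu)$ takes a single value more than $7n/8$ times.
\end{lemma}
\begin{proof}
Consider the cochain that sends each edge to its class in $\Z^{\text{edges}}/\langle\partial\tau:\tau\in\Sigma\rangle$. By Lemma \ref{cone}, whp it agrees with a coboundary on some graph $B$ that avoids $v$ and satisfies the hypotheses of Lemma \ref{giant}. Whenever such a graph exists, choose it as a function of $\Sigma$. It is then independent of the link of $v$ in $Y(t_0)$. So whp, for all $v$ and $\Sigma$, the intersection of $B$ with this link has a component with at least $0.878n$ vertices.

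The cochain $f$ is a homomorphic image of the one above, so $f(xy)=g(y)-g(x)$ on $B$ for some $g$. On the large component, $f(vu)-g(u)$ is constant. In any cut of $B$, each vertex on the smaller side has at least $0.38n$ neighbours on the other side. As $\delta_1$ is small, $g$ is therefore constant on all but $0.002n$ vertices of $B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{onlysmall}]
We first construct sets $\Sigma$ for Lemma \ref{hub}. Write $Y-v$ for the subcomplex on the vertices other than $v$. Its cocycles, extended by zero, violate $O(n)$ faces of $Y$.

For (i), let $\Sigma$ consist of the faces avoiding $v$ that are violated by no $\F_p$-cocycle of $Y(t_-)-v$ with support of size at most $\delta_1N$. Such cocycles have $w\le0.1$. As $b\ge0.68-2w$, Theorem \ref{dich} shows that every cocycle of $Y(t_-)-v$ with $w\le0.1$ has $w=o(1)$. The cocycles with $w\le0.1$ therefore form a subspace. A face violated by one member of a subspace is violated by at least half of its members. So $\Sigma$ misses only $o(n^3)$ triangles of $F$.

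For (ii), Corollary \ref{dim} shows that over every field the restrictions to $F$ of the cocycles of $Y(c_2)-v$ have dimension $o(N)$. We may assume that this bound is $o(\eps_n^2N)$. As long as the shadow misses $\eps_nn^3$ triangles of $F$ avoiding $v$, each arrival lowers this dimension with probability $\Omega(\eps_n)$. So for a given field and vertex, this cannot last for a time $\eps_n/2$, except with probability $e^{-\Omega(\eps_n^2N)}$.

Apply this first to $\Q$, up to time $c_2+\eps_n/2$. Then apply it, up to time $t_+$, to the $O(N)$ primes dividing the order of the torsion of $H_1(Y(c_2+\eps_n/2)-v;\Z)$. Take the resulting shadows as the sets $\Sigma$. For any other prime, the $\F_p$-shadow contains the rational shadow just constructed. Hence every $\F_p$-cocycle of $Y(t_+)$ violates no face of one of these sets. In particular it has $w=o(1)$.

Now let $f$ be a cocycle as in (i) or (ii). By Lemmas \ref{cone} and \ref{local}(iii), after subtracting a coboundary it vanishes on all but $o(N)$ edges of the core. By Lemma \ref{collapse}, after subtracting multiples of the small cocycles $g_j$, its support has size $o(N)\le\delta_1N$.

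We finish by induction on the size of the support. We may assume that $f$ is a circuit whose support cannot be made smaller by adding a coboundary. Then at every vertex the value given by Lemma \ref{hub} is $0$. So the support is a cluster with maximum degree at most $n/8$, and it is small by Lemma \ref{cluster}(i).
\end{proof}

\section{From the mixing property to the Cohen--Lenstra distribution}\label{secCL}

Let $G_m\subset H_1(Y_m;\Z)$ be the common kernel of the small rational cocycles, and let $r_m$ be its torsion-free rank. This subgroup is a direct summand containing $\Gamma_m$, and it equals $\Gamma_m$ when $r_m=0$. Call a face \emph{inner} if its three edges are frozen in $Y_m$. Call it \emph{harmless} if some small integral cocycle has value $\pm1$ on its boundary.

Suppose that $\tau$ is the next face to arrive, after time $t_0$. If $\tau$ is inner, then $G_{m+1}=G_m/\langle\partial\tau\rangle$. If $\tau$ is harmless, witnessed by $f$, then $H_1(Y_m;\Z)=\Z\partial\tau\oplus\ker f$, and Lemma \ref{circuit}(iv) gives $G_{m+1}\simeq G_m$. The same lemma gives $r_m-r_{m+1}\in\{0,1\}$ in all cases.

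By the \emph{window} we mean the indices $m$ that occur between times $t_-$ and $t_+$.

\begin{lemma}\label{mix}
Fix an odd $a>1$. Whp the following hold for all $m$ in the window.
\begin{enumerate}[(i)]
\item More than half of all faces are inner, and all but $o(n^3)$ of the others are harmless.
\item The class in $G_m/aG_m$ of a uniform oriented inner face has all nontrivial Fourier coefficients $o(1)$.
\end{enumerate}
Moreover, whp $r_m$ is larger than any given constant at the start of the window and is $0$ at its end.
\end{lemma}
\begin{proof}
An edge that is not frozen lies in the support of a small rational circuit. By Lemmas \ref{cluster}(ii) and \ref{circuit}(ii), for all but $o(N)$ such edges this circuit has values $\pm1$. All but $2\ell$ of the faces through such an edge are then harmless. The frozen graph differs from $F$ in $o(N)$ edges, so (i) follows.

A nonzero homomorphism $G_m\to\Z/a\Z$ extends to $H_1(Y_m;\Z)$, so it is given by a cocycle $f$. By Theorem \ref{dich}, it suffices to exclude $w(f)=o(1)$. In that case take a prime $p\mid a$. Proposition \ref{onlysmall}(i) and Lemma \ref{circuit}(iii) express $f$ as a sum of a coboundary, small integral cocycles, and $pf'$, where $f'$ is a cocycle modulo $a/p$. Small integral cocycles vanish on frozen edges, so $w(f')=o(1)$. By induction on $a$, the cocycle $f$ vanishes on $G_m$, a contradiction.

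At a fixed time $t\in[t_0,c_2)$, the cocycles of the core have dimension at least $(\Delta(t)-o(1))N$. The restrictions to the core of small cocycles and coboundaries span a space of dimension $o(N)$, by Lemma \ref{local}(iii). So $r_m=\Omega(N)$ at time $t$, and $r_m\to\infty$ at time $t_-$ because $\eps_n\to0$ slowly.

At time $c_2$ we have $r_m=o(N)$, by the proof of Corollary \ref{dim}. While $r_m>0$, there is a surjection $G_m\to\Z$. By (i) and (ii), the next face is inner and has nonzero image with probability at least $1/4$. So $r_m$ reaches $0$ within $o(N)$ further steps.
\end{proof}

Properties (i) and (ii) depend only on $Y_m$. When we use them to describe the next arrival, as we just did, we stop the process at their first failure.

The next lemma provides a torsion-free starting point. Take $\delta$ from Theorem \ref{thALLM} with $c=4$, and fix a prime $p$. Call $m\le N$ \emph{exceptional} if at least $\delta N$ faces of $Y_m$ lie in $\F_p$-cycles, but its $\F_p$-shadow contains at most a proportion $\delta/4$ of all faces.

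\begin{lemma}\label{reverse}
The expected number of exceptional indices is at most $2/\delta$.
\end{lemma}
\begin{proof}
Let $x$ be this expectation. Given $Y_m$, the last face is uniform among its faces. So if $m$ is exceptional, the last face lies in a cycle with probability at least $\delta$. On the other hand, the exceptional indices form an interval. If $m-1$ is exceptional, the next face creates a cycle with probability at most $\delta/2$. Hence $\delta x\le1+\delta x/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CL}]
Fix large integers $L$ and $k$, and put $a=\prod_ip_i^k$. We will let $n$, $k$ and $L$ tend to infinity in this order. Let $m_L$ be the first index in the window with $r_m=L$. This is a stopping time, and whp it exists.

By Lemma \ref{mix}, the $\F_{p_i}$-shadow has density at most $p_i^{-r_m}+o(1)$. This is less than $\delta/4$ as long as $r_m$ exceeds a constant $L_0$. If $\delta N$ faces of $Y_{m_L}$ lie in $\F_{p_i}$-cycles, there are thus at least $L-L_0$ exceptional indices. By Lemma \ref{reverse} and Theorem \ref{thALLM}, with probability $1-O(s/L)-o(1)$ the $\F_{p_i}$-cycles of $Y_{m_L}$ are spanned by hollow simplices for every $i$. Comparing dimensions, the same then holds over $\Q$, and at all earlier steps. So $T\ge m_L$, there is no $p_i$-torsion, and
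\[G_{m_L}/aG_{m_L}\simeq(\Z/a\Z)^L.\]

The number of steps needed for the next $L+1$ inner faces to arrive is bounded in probability. Whp all other faces arriving meanwhile are harmless, and no arrival completes a hollow simplex. By Lemma \ref{mix}(ii), each inner face is asymptotically uniform in the current group $G_m/aG_m$, which has bounded order. So just before the last of them arrives, $G_m/aG_m$ is asymptotically distributed as
\[\bigoplus_{i=1}^s\operatorname{cok}(M_i)\otimes\Z/p_i^k\Z,\]
where the $M_i$ are independent Haar random $L\times L$ matrices over $\Z_{p_i}$.

With probability tending to $1$ as $k\to\infty$, the exponent of this group divides $\prod_ip_i^{k-1}$. Then $G_m$ is finite, so $G_m=\Gamma_m$, and the displayed group is the sum of its $p_i$-Sylow subgroups. Each of the first $L$ inner faces has lowered $r_m$, so none of them created a rational cycle. Harmless faces create none either. The last inner face does create one, so $m=T$. By \cite{FW}, the law of $\operatorname{cok}(M_i)$ tends to the Cohen--Lenstra distribution as $L\to\infty$. This proves the limit formula for $\Gamma_T$. It also shows that whp $r_T=0$ and $T$ lies in the window.

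It remains to compare $\Gamma_T$ with the other torsion groups. Up to step $T$, each arriving face either has a boundary class of infinite order or completes a hollow simplex. In both cases the old torsion group embeds in the new one.

At step $T+1$, we divide by an element that is asymptotically uniform in any finitely many odd Sylow subgroups. In the limit, its order is divisible by $p$ with probability $\Omega(1/p)$, independently for different odd $p$. Since $\sum1/p=\infty$,
\begin{equation}\label{drop}
|\Gamma_T|/|\Gamma_{T+1}|\to\infty\quad\text{in probability.}
\end{equation}

Afterwards $r_m=0$. The torsion can grow only when $\partial\tau$ has infinite order, and its order is then multiplied by the greatest common divisor of the values of the integral cocycles on $\partial\tau$. Some small rational circuit $f$ violates $\tau$. Scale it to be a primitive integral cocycle, and let $S$ be its support. Hadamard's inequality gives $\log|f(\partial\tau)|=O(|S|)$. By Lemma \ref{circuit}(ii), $|f(\partial\tau)|=1$ unless $S\in\mathcal S_2\cup\mathcal S_1^+$. Each $S$ occurs at most once, since it supports no cocycle after this step. By Lemma \ref{cluster}(ii), the product of all later growth factors is bounded in probability. Together with \eqref{drop}, this shows that whp $LT_n\simeq\Gamma_T$.
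\end{proof}

\section{The $2$-Sylow subgroup}\label{sectwo}

We prove Theorem \ref{two}. For $\Gamma=LT_n$, put $c=3$. A \emph{strip} is a copy of the M\"obius strip with vertices $v_i$ and faces $v_iv_{i+1}v_{i+2}$, where $i\in\Z/5\Z$. Call it \emph{good} if its faces lie in $Y(t_0)$, no other face of $Y(c)$ contains an edge $v_iv_{i+1}$, and all the edges $v_iv_{i+2}$ lie in $F(t_0)$.

Consider a time in $[t_0,c]$ at which $r_m=0$. Whp this includes time $c$ and step $T$. For a good strip, the class $x=\sum_i[v_iv_{i+1}]$ satisfies $2x=\sum_i[v_iv_{i+2}]\in G_m=\Gamma_m$, so $x$ is torsion. The indicator of the five edges $v_iv_{i+1}$ is an $\F_2$-cocycle with value $1$ on $x$. Hence $h$ vertex-disjoint good strips force $\Rank_2(\Gamma_m)\ge h$.

Let $W$ count the $h$-tuples of vertex-disjoint good strips. Fix $h$ disjoint strips, and first leave out their faces. By the local description in the proof of Lemma \ref{local}, the conditions on their $10h$ edges hold with probability $(e^{-c}\alpha(t_0))^{5h}+o(1)$. Putting the faces back keeps frozen edges frozen. Thus $\E W\ge\mu^h-o(1)$ for a constant $\mu>0$.

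On the other hand $W\le R^h$, where $R$ is the number of strips in $Y(t_0)$. A strip has five faces and five vertices, and each nonempty proper subfamily has more vertices than faces. So the moments of $R$ converge to those of a Poisson variable, and $\limsup\E W^2\le(O(h))^{2h}$. The theorem follows from $\P(W>0)\ge(\E W)^2/\E W^2$.\qed

\section{Two probability estimates}\label{secbounds}

\begin{proof}[Proof of Lemma \ref{cluster}]
Split the times after $t_0$ into intervals $[t,t']$ with $t'=t+0.001$. Suppose that $S$ is a cluster at some time in this interval. Then the faces of a tree on $S$ have arrived by time $t'$, and at most one face with exactly one edge in $S$ has arrived by time $t$. An edge $xy\in S$ lies in at least $n-\deg_Sx-\deg_Sy$ faces of the latter kind. So for a given tree with $s$ edges, the probability is at most
\begin{equation}\label{treeprob}
e(1+ts)\Big(\frac{t'}n\Big)^{s-1}\prod_{xy\in S}\exp\Big(-t+\frac tn(\deg_Sx+\deg_Sy)\Big).
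\end{equation}

(i) Let $\gamma>0$ be small and put $\delta_0=\gamma^2$. Call a vertex a \emph{hub} if its degree in $S$ exceeds $\gamma n$. There are at most $2s/(\gamma n)\le\gamma n$ hubs, so there are $e^{o(s)}$ choices for the set of hubs. Fix this set. Give each face the weight $t'/n$, and give an edge containing $i$ hubs the weight
\[u_i=\exp\big(-t(1-i/8-2\gamma)+t/1000\big).\]
Put $(z_0,z_1,z_2)=(0.14,\,0.36,\,1)$. We claim that the trees rooted at an edge containing $i$ hubs have total weight at most $z_i$.

A child edge keeps one endpoint of its parent and has one new endpoint, which is a hub for at most $\gamma n$ choices. We drop the distinctness requirements between different branches and use induction on the depth. The claim then follows from
\[u_0e^{t'(2z_0+2\gamma)}\le z_0,\qquad u_1e^{t'(z_0+z_1+2\gamma)}\le z_1,\qquad u_2e^{t'(2z_1+2\gamma)}\le z_2.\]
For $\gamma=0$ and $t=2.75$, the left sides are less than $0.139$, $0.358$ and $0.93$. For small $\gamma$ they decrease in $t$. So the inequalities hold for all $t\ge t_0$.

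By \eqref{treeprob}, the expected number of clusters in question with $s$ edges is at most $e(1+ts)Ne^{o(s)-ts/1000}$. The sum over $s>\ell$ and over all intervals is $o(1)$.

(ii) Label the edges of $S$ in all $s!$ ways. There are $s^{s-1}$ rooted trees on the labels, $N$ choices for the root edge, and at most $2n$ choices for each other edge given its parent. So there are at most $Ne^s(2n)^{s-1}$ trees. Expose the edges in a fixed order with parents first. If the cycle rank is at least $j$, then at least $j$ new endpoints have appeared before, which gives a factor $(s(s+1)/n)^j$. A further face with two edges in $S$ gives a factor $s^2t'/n$.

For $s\le\ell$, the expected count is therefore at most $n^{2-j}$, respectively $n^{1-j}$, times a polynomial in $s$ and $t$, times $(2t'e^{1-(1-o(1))t})^s$. The base of this power is less than $0.96$ at $t_0$ and decays exponentially in $t$. So the sum over $s$ and over the intervals converges.
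\end{proof}

\begin{proof}[Proof of Lemma \ref{giant}]
First keep the edges with probability $2.74/n$, and fix a large $M$. The exploration of the first $M$ vertices of a component asymptotically dominates a Poisson branching process with mean $2.74\cdot0.882$. This process survives with probability greater than $0.8807$. So the expected number of vertices in components of size at least $M$ exceeds $0.8805n$. This number changes by at most $2M$ when one edge changes, and each counted vertex is certified by at most $M$ edges. By Talagrand's inequality, it is at least $0.88n$ with probability $1-e^{-\Omega(n)}$.

Now add each edge with probability $0.01/n$. If no component reaches $0.878n$ vertices, the components counted above split into two groups, each with at least $0.001n$ vertices, that are joined by no new edge. The larger group has at least $0.44n$ vertices, so $B$ has $\Omega(n^2)$ edges between the groups. Each of the at most $2^{n/M}$ splittings survives with probability $e^{-\Omega(n)}$, where the constant does not depend on $M$. Take $M$ large.
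\end{proof}

\end{document}
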